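\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Ss}{\mathbb S}
\newcommand{\Q}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\pv}{\operatorname{p.v.}\!}

\title[Convergence of the $Q$-curvature flow of arbitrary order]{Quantitative stability at every energy level and convergence of the $Q$-curvature flow of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $2\le k<n/2$, and suppose that the GJMS operator of order $2k$ on a closed $n$-manifold is positive and has a nonnegative Green's function. We prove a one-sided {\L}ojasiewicz inequality for the total $Q$-curvature at every energy level, including those at which bubbles form. The only further assumption is that the mass is positive where the Weyl tensor vanishes to high order. Consequently the nonlocal $Q$-curvature flow converges smoothly from every initial metric in the conformal class. This extends to all orders the theorems of Brendle and of Gong, Lee and Wei for $k=1,2$. If the manifold is locally conformally flat or $n\le 2k+3$, we also show that one point of negative mass would force an open set of solutions to blow up.
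\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The $k$-th order $Q$-curvature flow}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$, and let $k$ be an integer with $2\le k<n/2$. We write $P=P_g$ for the GJMS operator \cite{GJMS} with leading part $(-\Delta)^k$, and put
\[
a=\frac{n-2k}{2},\qquad p=\frac{n+2k}{n-2k}.
\]
The metric $u^{2/a}g$ has $Q$-curvature $a^{-1}u^{-p}Pu$. Up to a constant factor, its normalized total $Q$-curvature is
\[
\Q(u)=\Q_g(u)=\frac{\int_M uPu}{\big(\int_M u_+^{p+1}\big)^{2/(p+1)}} .
\]
We assume throughout that
\begin{itemize}
\item[(H1)] $P$ is positive definite;
\item[(H2)] the kernel $G(x,y)$ of $G=P^{-1}$ is nonnegative.
\end{itemize}
Then $\|u\|^2=\int_M uPu$ is a Hilbert norm on $W^{k,2}(M)$. After a change of time, the gradient flow of $\Q$ in this norm is
\begin{equation}\label{flow}
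\partial_tu=-u+\mu(u)\,G(u^p),\qquad \mu(u)=\frac{\|u\|^2}{\int_M u^{p+1}} .
\end{equation}
Its positive stationary points are the conformal metrics of constant $Q$-curvature.

Gursky and Malchiodi \cite{GM} introduced \eqref{flow} for $k=2$, and proved sequential convergence for suitable data of low energy. At higher energy bubbles may form. For the Yamabe flow, Brendle \cite{B1,B2} excluded this by means of the positive mass theorem. Gong, Lee and Wei \cite{GLW} recently did the same for \eqref{flow} with $k=2$. For $k\ge3$ there are results on existence \cite{MV,MN} and on compactness and its failure \cite{GKW1,GKW2}, but we know of no convergence theorem for arbitrary initial data.

Andrade, K\"onig, Ratzkin and Wei \cite{AKRW} extended the stability theorem of Engelstein, Neumayer and Spolaor \cite{ENS} to all $k$. They showed that $\Q-\inf\Q$ controls a power of the distance to the minimizers, and they raised the question of the convergence of the flow. Their estimate concerns the lowest energy level, where minimizing sequences are compact. A general solution of \eqref{flow} may approach any level, so one needs an estimate that survives the loss of compactness.

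\subsection{Stability at every level and convergence}
Let $d=\lfloor a\rfloor$, let $W$ be the Weyl tensor, and set
\[
Z=\{x\in M:\ \nabla^iW(x)=0\ \text{ for } 0\le i\le d-2\}.
\]
Thus $Z=M$ if $n\le2k+3$ or if $g$ is locally conformally flat. In these two cases the mass $m(x)$ is the constant term of $G(x,\cdot)$ in conformal normal coordinates, as in \cite{MV,AKRW}. In Section~\ref{sec:mass} we define $m$ on $Z$ in general. Our last hypothesis is
\begin{itemize}
\item[(H3)] $m>0$ on $Z$, or $(M,g)$ is conformal to the round sphere.
\end{itemize}
It is vacuous if $n\ge2k+4$ and $W$ has no zeros, which is the generic situation in these dimensions. No positive mass theorem is proved or used here. The size of the gradient of $\Q$ is measured by
\[
R(u)=\frac{\|u-\mu(u)G(u^p)\|}{\|u\|}.
\]

\begin{theorem}\label{thm:loj}
Assume {\rm(H1)--(H3)}. For every $\Lambda>0$ there are $C,\eta>0$ and $\theta\in(0,1]$ such that
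\begin{equation}\label{loj}
\Q(u)-\Lambda\le C\,R(u)^{1+\theta}
\end{equation}
for all nonzero $u\ge0$ in $W^{k,2}(M)$ with $\Q(u)\le\Lambda+\eta$.
\end{theorem}

\begin{theorem}\label{thm:flow}
Assume {\rm(H1)--(H3)}. For every smooth $u_0>0$, the solution of \eqref{flow} with $u(0)=u_0$ exists for all time and converges in $C^\infty(M)$ to a positive function $u_\infty$. The metric $u_\infty^{2/a}g$ has constant positive $Q$-curvature. The convergence is at least polynomially fast.
\end{theorem}

Theorem~\ref{thm:loj} also carries the estimate of \cite{AKRW} from the minimum to every level. It restricts the energies of solutions without any compactness of the solution set.

\begin{corollary}\label{cor}
Assume {\rm(H1)--(H3)}.
\begin{itemize}
\item[(i)] For every $\Lambda>0$ there are $C,\eta>0$ and $\gamma\ge0$ with the following property. If $u\ge0$ and $\Lambda\le\Q(u)\le\Lambda+\eta$, then some $v\ge0$ with $\Q(v)\le\Lambda$ satisfies
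\[
\big(\|u-v\|/\|u\|\big)^{2+\gamma}\le C\,(\Q(u)-\Lambda).
\]
\item[(ii)] The values of $\Q$ at the constant $Q$-curvature metrics in $[g]$ form a well-ordered subset of $\R$.
\end{itemize}
\end{corollary}

\subsection{Blow-up and slow convergence}
The sign in (H3) is the one that decides the behaviour of the flow.

\begin{theorem}\label{thm:blow}
Assume {\rm(H1)} and {\rm(H2)}, and suppose that $m(x_0)<0$ at an interior point $x_0$ of $Z$. Then there is a nonempty open set of smooth positive initial data for which the solution of \eqref{flow} concentrates into one bubble as $t\to\infty$. In particular these solutions do not converge.
\end{theorem}

So when $n\le2k+3$ or $g$ is locally conformally flat, only the borderline case $\min m=0$ is left undecided. Finally, the polynomial rate in Theorem~\ref{thm:flow} cannot be replaced by an exponential one. The following analogue of an example in \cite{CCR} confirms an expectation stated in \cite{AKRW}.

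\begin{proposition}\label{prop:slow}
On the degenerate product $\Ss^1(\tau_0)\times\Ss^{n-1}$ of \cite{AKRW} there are smooth solutions of \eqref{flow} with $\|u(t)-u_\infty\|\simeq t^{-1/2}$ as $t\to\infty$.
\end{proposition}

The plan of the proof is Brendle's. A function with small gradient is compared, by convexity, with a test function made of a smooth solution and several bubbles. We also borrow from \cite{B1} the $L^p$--$L^1$ argument in Section~\ref{sec:limit}. As in \cite{B2,GLW}, the energy of one bubble is lowered by using the stability of the round sphere.

Two further arguments make the proof work for every $k$. First, the usual estimates on the interaction of bubbles are replaced by an exact inequality, Lemma~\ref{lem:super}. It combines Toland's duality \cite{To} with the Cauchy--Schwarz inequality, in the spirit of the convexity inequality for gradients \cite{LL}. Second, we determine the sign of the second variation at the sphere without a formula for $P$, by expanding the Poincar\'e metric in a variable in which the relevant series have positive coefficients. Related second variations appear in \cite{Mat} for $n=2k$ and in \cite{LY} for $k=2$; see also \cite{GKW1,GKW2}.

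Sections~\ref{sec:not} and~\ref{sec:pre} fix notation and recall known facts. Sections~\ref{sec:sphere} and~\ref{sec:test} construct the test bubbles. Theorem~\ref{thm:loj} is proved in Section~\ref{sec:loj}, and the results on the flow in Sections~\ref{sec:conv} and~\ref{sec:blow}.

\section{Notation}\label{sec:not}
\begin{itemize}
\item $q=(p+1)/p\in(1,2)$ and $\nu=2(d+1-a)>0$.
\item $|\cdot|_s$ and $\|\cdot\|_{k,s}$ are the norms of $L^s$ and $W^{k,s}$, and $\langle u,v\rangle=\int_MuPv$.
\item $A\lesssim B$ means $A\le CB$, and $A\simeq B$ means $A\lesssim B\lesssim A$.
\item $\chi$ is a radial cutoff on $\R^n$, equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$, and $\chi_\delta=\chi(\cdot/\delta)$.
\item $b|y|^{-2a}$ is the fundamental solution of $(-\Delta)^k$ on $\R^n$.
\item $B_{\xi,\eps}(y)=c_0\eps^a(\eps^2+|y-\xi|^2)^{-a}$, with $c_0$ chosen so that $(-\Delta)^kB_{\xi,\eps}=B_{\xi,\eps}^p$.
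\item $S$ is the value of $\Q$ on the round sphere at $u=1$, and $\beta=\frac kn S^{n/2k}$.
\item $I(u)=\frac12\|u\|^2-\frac1{p+1}\int_Mu_+^{p+1}$. This functional is $C^2$, with gradient $I'(u)=u-G(u_+^p)$.
\end{itemize}
We have $\max_{\alpha>0}I(\alpha u)=\frac kn\Q(u)^{n/2k}$. For $u\ge0$ the maximum is attained when $\mu(\alpha u)=1$.

\section{Preliminaries}\label{sec:pre}

\subsection{Conformal normal coordinates and the mass}\label{sec:mass}
For $x\in M$ there are a metric $g_x=\varphi_x^{2/a}g$ and coordinates $y$ centered at $x$ in which
\begin{equation}\label{cnc}
g_x=\exp h_x,\qquad \operatorname{tr}h_x=0,\qquad h_x=O(|y|^2),\qquad h_x(y)y=O(|y|^{n+1}).
\end{equation}
To obtain them, take the coordinates of \cite{LP} and divide the metric by the $n$-th root of its determinant. Locally they depend smoothly on $x$, and we fix such families. After scaling $g$, they are defined for $|y|<3$.

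Let $T_x$ be the Taylor polynomial of $h_x$ of degree $d$, and let $\dot W$ be the linearization of the Weyl tensor at the Euclidean metric. By \cite{B2}, a trace-free symmetric polynomial matrix $T=O(|y|^2)$ with $T(y)y=0$ satisfies
\begin{equation}\label{inj}
\dot W(T)\equiv0\quad\Longrightarrow\quad T=0 .
\end{equation}
Applying this to the lowest homogeneous part of $T_x$ shows that $Z=\{x:T_x=0\}$.

Let $x\in Z$, and let $f$ be radial with $|\partial^if|\lesssim|y|^{-2a-i}$ for $i\le 2k$. Then $E=(P_{g_x}-(-\Delta)^k)f$ satisfies
\begin{equation}\label{mean}
|E|\lesssim|y|^{d+1-n},\qquad \text{the mean of $E$ over $|y|=r$ is } O(r^{2d+2-n}).
\end{equation}
The first bound holds because $h_x=O(|y|^{d+1})$, and terms of degree at least two in $h_x$ obey the second. In the mean of the linear term, we may replace $h_x$ by its $O(n)$-average. That average is $O(|y|^{n+1})$ by \eqref{cnc}. The same proof applies to $\exp(\chi_\delta h_x)$, uniformly in $\delta$.

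By \eqref{mean} the following principal values exist, and we define
\begin{equation}\label{massdef}
m(x)=-b^2\inf_\Gamma\ \pv\int_M\Gamma P_{g_x}\Gamma\qquad(x\in Z).
\end{equation}
Here $\Gamma$ runs over the smooth functions on $M\setminus\{x\}$ that equal $|y|^{-2a}$ near $x$. Put $\Gamma_0=\chi|y|^{-2a}$ and $\phi_x=P_{g_x}\Gamma_0$ on $M\setminus\{x\}$. Then $\phi_x\in L^q$ by \eqref{mean}. Since $C_c^\infty(M\setminus\{x\})$ is dense in $W^{k,2}(M)$, completing the square gives
\begin{equation}\label{massformula}
m(x)=b^2\Big(\int_M\phi_xP_{g_x}^{-1}\phi_x-\pv\int_M\Gamma_0\phi_x\Big).
\end{equation}
In particular $m$ is finite and continuous along our families of coordinates.

If $g$ is conformally flat near $x$, we take flat coordinates, so that $\phi_x=0$ near $x$. If $n\le2k+3$, then $\phi_x=O(|y|^{4-n})$; see \cite{Mi,MV}. In both cases the Green's function is $G_x=b(\Gamma_0-P_{g_x}^{-1}\phi_x)$. Its constant term is $-b\int G_x\phi_x$, which equals \eqref{massformula}.

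\subsection{Some auxiliary results}
We have $G(x,y)\lesssim\operatorname{dist}(x,y)^{-2a}$, and $G>0$ near the diagonal. A nonzero weak solution $u\ge0$ of $Pu=u^p$ is continuous, by standard regularity theory. Its zero set is open because $u=G(u^p)$. Hence $u$ is positive and smooth.

For $\omega=(\omega',\omega_0)$ in the closed unit ball $D$ of $\R^n\times\R$, define
\[
V^\omega_{x,\eps}=\varphi_x\,\chi\,B_{\eps\omega',\,\eps e^{\omega_0}},\qquad V_{x,\eps}=V^0_{x,\eps}.
\]
Let $E_{x,\eps}$ be the span of $V_{x,\eps}$ and of the $\omega$-derivatives of $V^\omega_{x,\eps}$ at $0$. The next lemma is Struwe's decomposition \cite{Ma}, combined with the classification in \cite{WX}.

\begin{lemma}\label{lem:struwe}
Let $u_j\ge0$, $I(u_j)\to\ell$ and $I'(u_j)\to0$. Along a subsequence,
\[
u_j=u_\infty+\sum_{i=1}^NV_{x_{ij},\eps_{ij}}+o(1)\ \text{ in }W^{k,2},\qquad \ell=I(u_\infty)+N\beta .
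\]
Here $N\ge0$, $u_\infty\ge0$ solves $Pu=u^p$, and $\eps_{ij}\to0$. Moreover, for $i\ne l$,
\begin{equation}\label{sep}
\frac{\eps_{ij}}{\eps_{lj}}+\frac{\eps_{lj}}{\eps_{ij}}+\frac{\operatorname{dist}(x_{ij},x_{lj})^2}{\eps_{ij}\eps_{lj}}\to\infty .
\end{equation}
\end{lemma}

In this situation, let $K$ be the compact self-adjoint operator $Kv=G(pu_\infty^{p-1}v)$. Let $E_0$ be the sum of its eigenspaces with eigenvalue at least $1$, and set $\mathcal E_j=E_0+\sum_iE_{x_{ij},\eps_{ij}}$.

\begin{lemma}\label{lem:coer}
There is $c>0$ such that $I''(v)(w,w)\ge c\|w\|^2$ whenever $j$ is large, $\|v-u_j\|\le c$ and $w\perp\mathcal E_j$.
\end{lemma}

\begin{proof}
The map $v\mapsto v_+^{p-1}\in L^{n/2k}$ is uniformly continuous on bounded sets, so we may take $v=u_j$. Let $w_j\perp\mathcal E_j$ with $\|w_j\|=1$. Along a subsequence, let $w^0$ be the weak limit of $w_j$, and let $w^i\in\dot W^{k,2}(\R^n)$ be the weak limit of its rescaling at the $i$-th bubble. By \eqref{sep}, $\sum_{i\ge0}\|w^i\|^2\le1$ and
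\[
p\int_M u_j^{p-1}w_j^2\to p\int_Mu_\infty^{p-1}(w^0)^2+\sum_{i\ge1}p\int_{\R^n}B_{0,1}^{p-1}(w^i)^2 .
\]
Each term on the right is at most $(1-c)\|w^i\|^2$. For $i=0$ this follows from $w^0\perp E_0$. For $i\ge1$ it is the nondegeneracy of the bubble \cite{BWW}, since $w^i$ is orthogonal to $B_{0,1}$ and to its derivatives in $\xi$ and $\eps$.
\end{proof}

\section{The second variation at the round sphere}\label{sec:sphere}
Let $g_0$ be the round metric on $\Ss^n$. For a trace-free symmetric endomorphism $h$, the metric $g_0e^h$ has the same volume form as $g_0$.

\begin{proposition}\label{prop:TT}
There is $c>0$ such that every smooth trace-free and divergence-free $h$ satisfies
\[
\frac{d^2}{dt^2}\Big|_{t=0}\int_{\Ss^n}P_{g_0e^{th}}1\le-c\|h\|_{k,2}^2 .
\]
\end{proposition}

\begin{proof}
We use the construction of $P$ in \cite{FG,GZ}. A metric $\gamma$ has a formal Poincar\'e metric $dr^2+\gamma_r$. With $\varsigma=2e^{-r}$, the series $\varsigma^2\gamma_r=\gamma+O(\varsigma^2)$ is even, and the Einstein equation determines it uniquely through order $2k<n$. The mean curvature of the level sets of $r$ is
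\[
H=n+\frac{\operatorname{Scal}_\gamma}{2(n-1)}\varsigma^2+O(\varsigma^4).
\]
Put $\mathcal L=\partial_r^2+H\partial_r+\Delta_{\gamma_r}+a(n-a)$. There is $\mathcal U$, equal to $\varsigma^a$ times an even series with constant term $1$, such that
\begin{equation}\label{obs}
\mathcal L\,\mathcal U=c_k\,\varsigma^a(-\varsigma^2)^kP_\gamma1+\text{higher order terms},\qquad c_k>0 .
\end{equation}
For $\gamma=g_0$ we have $\gamma_r=\sinh^2r\,g_0$. We expand in the variable
\[
X=-\sinh^{-2}r=-\varsigma^2+O(\varsigma^4),
\]
and a subscript $j$ denotes the coefficient of $X^j$. The series $\sigma=(1-X)^{-1/2}=\tanh r$ has positive coefficients, and $\partial_r=-2\sigma^{-1}X\partial_X$.

Take $\gamma=g_0e^{th}$. The tensor $h$ will enter at order $t^2$ only through $L^2$ products, in which distinct eigenspaces of $\nabla^*\nabla$ are orthogonal. So we may assume that $(\nabla^*\nabla+2)h=\lambda h$, where $\lambda\ge2$, and that $|h|^2$ has mean $1$. We must show that the mean of the $t^2$-coefficient of $P_\gamma1$ is at most $-c\lambda^k$.

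\emph{Step 1. The first variation of $\gamma_r$.} The linearized Einstein equation is solved by $\sinh^2r\,\psi(r)h$, where
\[
\psi''+n\coth r\,\psi'=\lambda\sinh^{-2}r\,\psi,\qquad\psi_0=1.
\]
By uniqueness, this is the first variation of $\gamma_r$. With $\psi'=-2X\psi^*$, the equation becomes
\[
\partial_X\psi=\sigma\psi^*,\qquad 2(n-2-2X\partial_X)\psi^*=\lambda\sigma\psi .
\]
Induction on $j$ gives $\psi_j^*\ge c\lambda^{j+1}$ for $0\le j\le k-2$.

\emph{Step 2. The second variation of $H$.} Since $h$ is trace-free, $H=n\coth r+O(t^2)$. Let $\eta(r)$ be the mean over $\Ss^n$ of the $t^2$-coefficient of $H$. The Riccati equation $H'+|\mathrm{II}|^2=n$ gives $\eta'+2\coth r\,\eta=-\frac14(\psi')^2$, that is,
\[
\partial_X(\eta/X)=\tfrac12\sigma(\psi^*)^2 .
\]
The $t^2$-coefficient of the mean scalar curvature is $-\lambda/4$. Hence $\eta_0=0$ and $\eta_1=\lambda/(8(n-1))$. It follows that $\eta_j>0$ for $1\le j\le k$, and $\eta_k\ge c\lambda^k$.

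\emph{Step 3. The obstruction.} Let $\mathcal L^0$ be the operator $\mathcal L$ at $t=0$. Then
\[
\mathcal L^0(\sinh^{-a}r\,X^j)=\sinh^{-a}r\,\big(-4j(k-j)X^j+e_jX^{j+1}\big),
\]
where $e_j=(a+2j)(n-1-a-2j)$ is positive for $0\le j<k$. So at $t=0$ we have $\mathcal U=\sinh^{-a}r\,F$ with $F_j>0$ for $j<k$. Write $-\partial_r\mathcal U=\sinh^{-a}r\,F^*$. Modulo $X^k$, equation \eqref{obs} says
\[
(n-a-2X\partial_X)F^*=a(n-a)\sigma F .
\]
Thus $F^*_j>0$ for $j<k$, and $F_0^*=a$.

The first variation of $\mathcal U$ vanishes. Let $\sinh^{-a}r\,\tilde F$ be the mean of its $t^2$-coefficient, so that $\tilde F_0=0$. Averaging \eqref{obs} at order $t^2$ gives
\[
4j(k-j)\tilde F_j=e_{j-1}\tilde F_{j-1}-(\eta F^*)_j\qquad(1\le j<k).
\]
Hence $\tilde F_j\le0$ for $j<k$. The mean of the $t^2$-coefficient of $c_kP_\gamma1$ is therefore
\[
e_{k-1}\tilde F_{k-1}-(\eta F^*)_k\le-a\eta_k\le-c\lambda^k.\qedhere
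\]
\end{proof}

We need this for perturbations that are small only in a scale-invariant sense. Let $\varrho$ be the distance to a fixed point of $\Ss^n$, and put $\|h\|_*=\sum_{i\le k}\sup\varrho^i|\nabla^ih|$. Hardy's inequality states that
\begin{equation}\label{hardy}
\sum_{i\le k}|\varrho^{i-k}\nabla^if|_s\lesssim\|f\|_{k,s}\qquad(1<s<n/k).
\end{equation}
Every trace-free $h$ splits as $h=h^{TT}+\mathcal DY$. Here $h^{TT}$ is trace-free and divergence-free, $\mathcal DY$ is the trace-free part of $\mathcal L_Yg_0$, and $Y$ is orthogonal to the conformal Killing fields. Put $w_h=\frac an\operatorname{div}Y$. Elliptic estimates give $\|w_h\|_{k,s}\lesssim\|h\|_{k,s}$ for $1<s<\infty$.

\begin{lemma}\label{lem:exp}
There is a quadratic form $\mathcal H(h,w)$, bounded in the $W^{k,2}$ norms, such that
\[
\Q_{g_0e^h}(1+w)=S+\mathcal H(h,w)+o\big(\|h\|_{k,2}^2+\|w\|_{k,2}^2\big)
\]
as $\|h\|_*+\|w\|_{k,2}\to0$. Moreover $\mathcal H(h,w_h)\le-c\|h^{TT}\|_{k,2}^2$.
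\end{lemma}

\begin{proof}
Since $P$ is a natural operator of weight $2k$, the integral $\int uP_{g_0e^h}u$ is a finite sum of terms
\[
\int A(h)*\nabla^{i_1}h*\dots*\nabla^{i_l}h*\nabla^{i}u*\nabla^{i'}u ,
\]
with $A$ smooth and with at most $2k$ derivatives in total. Integrating by parts, we arrange that no factor carries more than $k$ derivatives.

Put $u=1+w$ and expand $A$. In a term of degree at least two in $(h,w)$, select two factors, including all factors $w$. Bound the others pointwise by $\|h\|_*$ times a power of $\varrho^{-1}$, and apply \eqref{hardy} to the selected two. This bounds the quadratic terms, and it bounds the higher ones by $C\|h\|_*(\|h\|_{k,2}^2+\|w\|_{k,2}^2)$. The denominator of $\Q$ does not depend on $h$ and is $C^2$ in $w$.

The linear term in $w$ vanishes because $u=1$ is a critical point. The linear term in $h$ vanishes because the sphere has no nonzero invariant trace-free symmetric tensor. This proves the expansion.

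Finally, $\Q$ is invariant under diffeomorphisms. At a critical point, the directions tangent to the orbit lie in the null space of the Hessian. These directions are $(\mathcal DY,\frac an\operatorname{div}Y)$. Hence $\mathcal H(h,w_h)=\mathcal H(h^{TT},0)$, and Proposition~\ref{prop:TT} applies.
\end{proof}

\section{Test bubbles}\label{sec:test}

\begin{proposition}\label{prop:test}
Assume {\rm(H3)}, and let $x_j\to x_0$ and $\eps_j\to0$. For large $j$ there are continuous maps $D\ni\omega\mapsto U_j^\omega\in W^{k,2}(M)$ such that
\[
\Q(U_j^\omega)\le S,\qquad \sup_{\omega\in D}\|U_j^\omega-V_{x_j,\eps_j}^\omega\|\to0 .
\]
\end{proposition}

\begin{proof}
On the round sphere we take the exact solutions. Otherwise, by conformal invariance, we may work with $g_{x_j}$. Pull back by diffeomorphisms tending to the identity, so that all the charts coincide on $|y|\le1$. We obtain metrics $g_j\to g_{x_0}$ in $C^\infty(M)$, with $g_j=\exp h_j$ in the chart.

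Fix a small $\delta>0$. Unmarked constants below are independent of $\delta$, $j$ and $\omega$. The symbol $o(1)$ refers to $j\to\infty$ with $\delta$ fixed, uniformly in $\omega$. Write $\eps=\eps_je^{\omega_0}$ and $B=B_{\eps_j\omega',\eps}$. Split the Taylor polynomial $T=T_{x_j}$ into homogeneous parts $T^l$, $2\le l\le d$, and set
\[
\Theta^2=\sum_{l<a}|T^l|^2\eps^{2l}+|T^a|^2\eps^{2a}\log(1/\eps).
\]
The last term is present only if $a$ is an integer and $a\ge2$.

\emph{Step 1. A test function on $\R^n$.} Put $\hat h=\chi_{4\delta}h_j$, $\hat T=\chi_{4\delta}T$ and $\hat g=\exp\hat h$. Up to a constant factor, $(\R^n,B^{2/a}dy^2)$ is the round sphere minus a point. The distance to that point is $\varrho\simeq\eps/(\eps+|y|)$. On the sphere, $\hat h$ and $\hat T$ are supported in $\{\varrho\gtrsim\eps/\delta\}$, and for $i\le k$
\[
\varrho^i|\nabla^i\hat T|\lesssim\sum_l|T^l|(\eps/\varrho)^l,\qquad \varrho^i|\nabla^i(\hat h-\hat T)|\lesssim(\eps/\varrho)^{d+1}.
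\]
Consequently
\begin{equation}\label{norms}
\|\hat h\|_*\lesssim\delta^2,\qquad\|\hat T\|_{k,2}\lesssim\Theta,\qquad\|\hat h-\hat T\|_{k,2}^2\lesssim\delta^\nu\eps^{2a}.
\end{equation}

The linearized Weyl tensor is a conformally covariant operator of second order that annihilates every $\mathcal DY$. So \eqref{hardy}, rewritten in the flat coordinates, gives
\[
\|\hat T^{TT}\|_{k,2}^2\gtrsim\eps^{2a}\int_{\eps<|y|<\delta}|\dot W(T)|^2|y|^{4+2k-2n}\,dy .
\]
By \eqref{inj}, finite dimensionality and scaling,
\[
\int_{r<|y|<2r}|\dot W(T)|^2\gtrsim\sum_l|T^l|^2r^{2l-4+n}.
\]
Summing over dyadic $r$, we get for large $j$
\begin{equation}\label{korn}
\|\hat T^{TT}\|_{k,2}^2\gtrsim\Theta^2 .
\end{equation}

Let $w=\chi_\delta w_{\hat T}$. Choose $s>2$ so that $(l+k)s<n$ for every integer $0\le l<a$. The pointwise bounds above give
\[
\|\hat T\|_{k,s}\le C_\delta\Big(\sum_{l<a}|T^l|\eps^l+|T^a|\eps^{n/s-k}\Big).
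\]
The function $w-w_{\hat T}$ is supported in $\{\varrho\lesssim\eps/\delta\}$. By H\"older's inequality and \eqref{hardy},
\begin{equation}\label{tail}
\|w-w_{\hat T}\|_{k,2}\le C_\delta\,\eps^{n/2-n/s}\|\hat T\|_{k,s}=o(1)\,\Theta .
\end{equation}
Set $\hat U=B(1+w)$. By Lemma~\ref{lem:exp} and \eqref{norms}--\eqref{tail}, for small $\delta$ and large $j$,
\begin{equation}\label{step1}
\Q_{\hat g}(\hat U)\le S-c\Theta^2+C\delta^\nu\eps^{2a}.
\end{equation}

\emph{Step 2. Transfer to $M$.} Choose a smooth function $\Gamma$ on $M\setminus\{x_0\}$ equal to $|y|^{-2a}$ near $x_0$. If $x_0\in Z$, then by (H3) and \eqref{massdef} we can require
\[
A:=\pv\int_M\Gamma P_{g_{x_0}}\Gamma<0 .
\]
Let $\delta$ be so small that $\Gamma=|y|^{-2a}$ for $|y|\le8\delta$, and define
\[
U=\chi_{2\delta}\hat U+(1-\chi_{2\delta})\,c_0\eps^a\Gamma .
\]
For $|y|\le2\delta$ we have $U=\hat U$, and for $|y|\le4\delta$ we have $g_j=\hat g$. For $|y|\ge2\delta$ we have $\hat U=B$. There $\eps^{-a}B\to c_0|y|^{-2a}$ with all derivatives. Hence
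\[
\int_MUP_{g_j}U-\int_{\R^n}\hat UP_{\hat g}\hat U=c_0^2\eps^{2a}(A_\delta+o(1)),
\]
where
\[
A_\delta=\int_{M\setminus\{|y|<4\delta\}}\Gamma P_{g_{x_0}}\Gamma-\int_{|y|>4\delta}|y|^{-2a}P_{\exp(\chi_{4\delta}h_{x_0})}|y|^{-2a}\,dy .
\]
The integrals of $U_+^{p+1}$ and $\hat U_+^{p+1}$ differ by at most $C_\delta\eps^n$. Together with \eqref{step1}, this gives a constant $c_1>0$ such that
\[
\Q_{g_j}(U)\le S-c\Theta^2+\eps^{2a}\big(C\delta^\nu+c_1A_\delta+o(1)\big).
\]

If $x_0\notin Z$, then $T_{x_j}\to T_{x_0}\ne0$, and so $\Theta^2/\eps^{2a}\to\infty$. If $x_0\in Z$, then $A_\delta=A+O(\delta^\nu)$ by \eqref{mean}. In both cases we can fix $\delta$ so that $\Q_{g_j}(U)\le S$ for all large $j$. The construction is continuous in $\omega$. Since $\|w\|_{k,2}\to0$, we also have $U-\chi B\to0$ in $W^{k,2}(M)$.
\end{proof}

\section{The gradient inequality (proof of Theorem \ref{thm:loj})}\label{sec:loj}

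\subsection{Superposition}
The following way of adding functions never increases the total energy.

\begin{lemma}\label{lem:super}
For $v_0,\dots,v_N\in W^{k,2}(M)$ put $f_i=(v_i)_+^p$ and $f=(\sum_if_i^q)^{1/q}$. Then
\[
\mathcal K(x,y):=f(x)f(y)-\sum_if_i(x)f_i(y)\ge0,
\]
and
\[
I(Gf)\le\sum_iI(v_i)-\frac12\iint G(x,y)\mathcal K(x,y)\,dx\,dy\le\sum_iI(v_i).
\]
\end{lemma}

\begin{proof}
Since $q<2$, we have $(\sum f_i^2)^{1/2}\le f$. So $\mathcal K\ge0$ by the Cauchy--Schwarz inequality. Let $J(f)=\frac1q\int f^q-\frac12\int fGf$. Young's inequality gives $I(Gf)\le J(f)$. Expanding $\|v_i-Gf_i\|^2\ge0$ gives $J(f_i)\le I(v_i)$. Finally $J(f)=\sum_iJ(f_i)-\frac12\iint G\mathcal K$, and $G\ge0$.
\end{proof}

\subsection{Comparison with a test function}
Theorem~\ref{thm:loj} will follow from the next statement.

\begin{proposition}\label{prop:seq}
Assume {\rm(H1)--(H3)}. Let $u_j\ge0$, $I(u_j)\to\ell$ and $\rho_j:=I'(u_j)\to0$. Then there are $C,\theta>0$ such that $I(u_j)-\ell\le C\|\rho_j\|^{1+\theta}$ along a subsequence.
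\end{proposition}

Pass to a subsequence as in Lemma~\ref{lem:struwe}, with each $x_{ij}$ convergent. Let $U_{ij}^\omega$ be the test bubbles of Proposition~\ref{prop:test} at $(x_{ij},\eps_{ij})$.

Let $\Pi$ be the orthogonal projection onto $E_0$. It commutes with $K$. It is bounded on $L^1$ and on $C^0$, because $E_0$ consists of smooth functions. Suppose $u_\infty>0$. For small $\zeta\in E_0$, the analytic implicit function theorem in $C^0(M)$ gives smooth positive functions $\bar u_\zeta$ with
\[
\bar u_0=u_\infty,\qquad\Pi(\bar u_\zeta-u_\infty)=\zeta,\qquad I'(\bar u_\zeta)\in E_0 .
\]
The function $\Phi(\zeta)=I(\bar u_\zeta)$ is analytic, and $\nabla\Phi(\zeta)=I'(\bar u_\zeta)$. If $u_\infty=0$, then $E_0=0$, and we put $\bar u_\zeta=0$ and $\Phi=0$.

Apply Lemma~\ref{lem:super} to $v_0=\bar u_\zeta$ and $v_i=\alpha_iU_{ij}^{\omega_i}$, and write $z=Gf$. Let the parameters $(\zeta,\alpha_i,\omega_i)$ range over a small fixed ball around $(0,1,0)$. By \eqref{sep}, $f-\sum f_i\to0$ in $L^q$. Therefore, uniformly in the parameters,
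\[
z=G(\bar u_\zeta^p)+\sum_{i=1}^N\alpha_i^pV^{\omega_i}_{x_{ij},\eps_{ij}}+o(1).
\]

Consider the scalar products of $z-u_j$ with the natural basis of $\mathcal E_j$. They are continuous in the parameters, and by \eqref{sep} they converge uniformly to a product of $N+1$ maps. The first is $\zeta\mapsto\Pi(G(\bar u_\zeta^p)-u_\infty)$, whose differential at $0$ is the invertible map $K|_{E_0}$. Each of the others sends $(\alpha,\omega)$ to the scalar products of $\alpha^pB_{\omega',e^{\omega_0}}-B_{0,1}$ with $B_{0,1}$ and its parameter derivatives. It is a local diffeomorphism vanishing at $(1,0)$.

By degree theory there are parameters $(\zeta_j,\alpha_{ij},\omega_{ij})\to(0,1,0)$ for which $z=z_j$ satisfies
\begin{equation}\label{orth}
z_j-u_j\perp\mathcal E_j,\qquad\|z_j-u_j\|\to0 .
\end{equation}
From now on $f$, $f_i$ and $\mathcal K$ refer to these parameters. Lemma~\ref{lem:coer} and Taylor's formula give
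\[
I(z_j)\ge I(u_j)-\|\rho_j\|\,\|z_j-u_j\|+\tfrac c2\|z_j-u_j\|^2\ge I(u_j)-C\|\rho_j\|^2 .
\]
For $i\ge1$ we have $\Q(v_i)\le S$, and hence $I(v_i)\le\beta$. Since $\ell=\Phi(0)+N\beta$, Lemma~\ref{lem:super} yields
\begin{equation}\label{main}
I(u_j)-\ell\le C\|\rho_j\|^2+\Phi(\zeta_j)-\Phi(0)-\frac12\iint G\mathcal K .
\end{equation}
If $u_\infty=0$, this proves Proposition~\ref{prop:seq} with $\theta=1$.

\subsection{The case of a positive weak limit}\label{sec:limit}
Now let $u_\infty>0$. Write $\bar u=\bar u_{\zeta_j}$, so that $f_0=\bar u^p\simeq1$. Put
\[
F=\Big(\sum_{i\ge1}f_i^q\Big)^{1/q},\qquad e=f-f_0\simeq\min(F,F^q),\qquad\kappa_j=\sum_i\eps_{ij}^a .
\]
Note that $|e|_1\lesssim|F|_1\to0$.

\begin{lemma}\label{lem:gain}
For large $j$ we have $\kappa_j\lesssim|e|_1\lesssim\iint G\mathcal K$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:test}, $v_i\gtrsim\eps_{ij}^{-a}$ on at least half of the ball of radius $\eps_{ij}$ about $x_{ij}$. Since $n-ap=a$, this gives the first inequality.

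For the second, the Cauchy--Schwarz inequality gives
\[
\mathcal K(x,y)\ge f(x)f(y)-f_0(x)f_0(y)-F(x)F(y)\ge c\,(e(x)+e(y))-F(x)F(y).
\]
Suppose that $F(y)\le\tau\le1$. If $F(x)\ge1$, then $F(x)F(y)\lesssim\tau e(x)$. If $F(x)\le1$, then
\[
F(x)F(y)\le\tau^{2-q}\max(F(x),F(y))^q\lesssim\tau^{2-q}(e(x)+e(y)).
\]
So for a small fixed $\tau$ we have $\mathcal K(x,y)\gtrsim e(x)$ whenever $F(y)\le\tau$. The measure of $\{F>\tau\}$ tends to zero. Hence $\int_{\{F\le\tau\}}G(x,y)\,dy\ge c>0$ for all $x$ and all large $j$. Since $G\mathcal K\ge0$ everywhere, the claim follows.
\end{proof}

\begin{lemma}\label{lem:grad}
For large $j$ we have $|\nabla\Phi(\zeta_j)|\lesssim\|\rho_j\|+|e|_1$.
\end{lemma}

\begin{proof}
Put $v=u_j-\bar u$ and $\mathcal N=u_j^p-\bar u^p-pu_\infty^{p-1}v$. The equations for $u_j$ and $\bar u$, together with \eqref{orth}, give
\[
v+\nabla\Phi=Kv+G\mathcal N+\rho_j,\qquad\Pi v+\nabla\Phi=\Pi Ge .
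\]
Thus
\[
K\Pi v=\Pi(Ge-G\mathcal N-\rho_j),\qquad(1-K)(1-\Pi)v=(1-\Pi)(G\mathcal N+\rho_j).
\]
The operator $K$ is invertible on $E_0$. It is compact on $L^r$, so $1-K$ is invertible on $\ker\Pi\subset L^r$. For $r=1$ and $r=p$ we conclude that
\begin{equation}\label{Lr}
|v|_r+|\nabla\Phi|\lesssim|G\mathcal N|_r+\|\rho_j\|+|e|_1 .
\end{equation}
For any $\eta>0$ and large $j$ we have $|\mathcal N|\le\eta|v|+C_\eta|v|^p$. We fix $\eta$ so small that the first term can be absorbed in \eqref{Lr}.

Define $s>1$ by $1/s=1/p+2k/n$. Then $G$ maps $L^s$ to $L^p$. Let $\Omega$ be the union of the balls of radius $L\eps_{ij}$ about the points $x_{ij}$. H\"older's inequality, applied on $\Omega$ and on its complement, gives
\[
\big||v|^p\big|_s\le|v|_{p+1}^p\,|\Omega|^{\frac1{p(p+1)}}+\|v\|_{L^{p+1}(M\setminus\Omega)}^{p-1}|v|_p .
\]
The first term is at most $C_L\kappa_j^{1/p}$. For $L$ and $j$ large, the coefficient of $|v|_p$ is as small as we wish. So \eqref{Lr} with $r=p$, together with Lemma~\ref{lem:gain}, gives
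\[
|v|_p^p\lesssim\kappa_j+\|\rho_j\|+|e|_1\lesssim\|\rho_j\|+|e|_1 .
\]
Now use \eqref{Lr} with $r=1$, and the boundedness of $G$ on $L^1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:seq}]
The {\L}ojasiewicz inequality for the analytic function $\Phi$ gives $\theta\in(0,1]$ with $|\Phi-\Phi(0)|\lesssim|\nabla\Phi|^{1+\theta}$ near $0$. By \eqref{main} and the last two lemmas,
\[
I(u_j)-\ell\le C\|\rho_j\|^{1+\theta}+C|e|_1^{1+\theta}-c|e|_1 .
\]
Since $|e|_1\to0$, the sum of the last two terms is nonpositive for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loj}]
If the theorem fails, there are $u_j\ge0$ with
\[
jR(u_j)^{1+1/j}<\Q(u_j)-\Lambda\le1/j .
\]
Normalize so that $\mu(u_j)=1$, and put $\ell=\frac kn\Lambda^{n/2k}$. Then $I(u_j)-\ell\simeq\Q(u_j)-\Lambda$ and $\|I'(u_j)\|\simeq R(u_j)\to0$. This contradicts Proposition~\ref{prop:seq}.
\end{proof}

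\section{Convergence (proofs of Theorem \ref{thm:flow}, Corollary \ref{cor} and Proposition \ref{prop:slow})}\label{sec:conv}

With $u_+$ in place of $u$ in the nonlinear terms, \eqref{flow} is an ordinary differential equation in $W^{k,2}(M)$. It preserves $\|u\|$, which we normalize to be $1$. Then
\begin{equation}\label{decay}
\|\partial_tu\|=R(u),\qquad\frac d{dt}\Q(u)=-2\Q(u)R(u)^2 .
\end{equation}
The vector field is bounded and Lipschitz on each set $\{\|u\|=1,\ \Q\le C\}$, so solutions exist for all time. By (H2), $u(t)\ge e^{-t}u(0)$.

Let $u(0)\ge0$ and $\mathcal D=\Q(u)-\Lambda$. As long as $0<\mathcal D\le\eta$, \eqref{loj} and \eqref{decay} give
\begin{equation}\label{length}
\|\partial_tu\|\lesssim-\frac d{dt}\mathcal D^{\theta/(1+\theta)},\qquad\frac d{dt}\mathcal D\le-c\,\mathcal D^{2/(1+\theta)} .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor}]
Start the flow at $u$. By \eqref{length} it reaches the level $\Lambda$, in finite or infinite time, along a path of length at most $C\mathcal D(0)^{\theta/(1+\theta)}$. This proves (i) with $2+\gamma=(1+\theta)/\theta$. A strictly decreasing sequence of critical values would violate \eqref{loj} at its limit. This proves (ii).
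\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Take $\Lambda=\lim_{t\to\infty}\Q(u(t))$. By \eqref{length}, $u(t)$ converges in $W^{k,2}$ at least polynomially fast. The limit $u_\infty$ is a nonzero nonnegative stationary point, so it is smooth and positive.

It remains to improve the convergence. The orbit is precompact in $W^{k,2}$. Hence the functions $\mu u^{p-1}$ split into a uniformly small part in $L^{n/2k}$ and a uniformly bounded part. For any large finite $s$, the Hardy--Littlewood--Sobolev inequality and interpolation then give
\[
|\mu G(u^p)|_s\le\tfrac12|u|_s+C_s .
\]
The equation is also locally solvable in $C^0(M)$, and
\[
u(t)=e^{-t}u_0+\int_0^te^{\tau-t}\mu\,G(u^p)(\tau)\,d\tau .
\]
This formula bounds $u$ in $L^s$, and then in a H\"older space, uniformly in time. So the $C^0$ solution is global and converges uniformly. In particular $u$ is bounded away from zero. Schauder estimates and the same formula now bound all derivatives of $u$. Interpolation completes the proof.
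\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:slow}]
By \cite{AKRW}, the positive constant $u_*$ of norm $1$ is a minimizer on this manifold. On the unit sphere of $\|\cdot\|$, its Hessian has a two-dimensional kernel, and $\Q(u)-\Q(u_*)\gtrsim\|u-u_*\|^4$ near $u_*$.

Near $u_*$, \eqref{flow} is a smooth differential equation on this sphere in $C^k(M)$. Apart from the double eigenvalue $0$, the spectrum of its linearization lies in $(-\infty,-c]$. So there is a two-dimensional center manifold of class $C^6$ \cite{Ca}, with coordinate $\zeta$. On it the flow is the gradient flow of $\frac12\log\Q$.

The function $\mathcal D=\Q-\Q(u_*)$ has zero Hessian on this manifold and is bounded below by $c|\zeta|^4$. Its Taylor expansion therefore begins with a positive definite quartic form. Hence $\mathcal D\simeq|\zeta|^4$ and $\mathcal D'\simeq-\mathcal D^{3/2}$. Thus $|\zeta|\simeq t^{-1/2}$ for every nonconstant solution on the center manifold.

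Every nearby solution approaches one on the center manifold exponentially fast. That solution is nonconstant unless the initial value lies on the strong stable manifold, which has codimension two.
\end{proof}

\section{Blow-up for negative mass (proof of Theorem \ref{thm:blow})}\label{sec:blow}

Let $x$ range over a closed ball in $Z$, centered at $x_0$, on which $m<0$. We compute in the metric $g_x$, and all estimates are uniform in $x$. Put
\[
V=V_{x,\eps},\qquad Y=\eps\partial_\eps V,\qquad v_x=-c_0P_{g_x}^{-1}\phi_x,\qquad\kappa=-c_0^2m(x)/b^2>0 .
\]

\emph{Step 1. Expansions.} As $\eps\to0$ we have $\eps^{-a}V\to c_0\Gamma_0$ and $\eps^{-a}Y\to ac_0\Gamma_0$ away from $x$. By the first bound in \eqref{mean} and dominated convergence in $L^q$,
\[
I'(V)=-\eps^a(v_x+o(1)),\qquad I''(V)Y=-a\eps^a(v_x+o(1)).
\]
The second bound in \eqref{mean}, together with \eqref{massformula}, gives
\[
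\eps\partial_\eps I(V)=\langle I'(V),Y\rangle=a\eps^{2a}\big(\|v_x\|^2+\kappa+o(1)\big).
\]
Hence $I(V)=\beta+\frac12\eps^{2a}(\|v_x\|^2+\kappa+o(1))$. Also $I''(V)v_x=v_x+o(1)$, and $v_x$ is asymptotically orthogonal to $E_{x,\eps}$.

Let $u\ge0$ satisfy $\mu(u)=1$. From now on, $o(\cdot)$ refers to $\eps+\|u-V\|\to0$. Choose $(x,\eps)$ by minimizing $\|u-\alpha V_{x,\eps}\|$ locally over $\alpha$, $x$ and $\eps$. Write $u=V+\eps^av_x+w$ and $\mathcal D=I(u)-\beta$. Taylor's formula gives
\begin{align*}
I'(u)&=I''(V)w+o(\eps^a+\|w\|),\\
\mathcal D&=\tfrac12\kappa\eps^{2a}+\tfrac12I''(V)(w,w)+o(\eps^{2a}+\|w\|^2).
\end{align*}
The projection of $w$ on $E_{x,\eps}$ is $o(\eps^a+\|w\|)$. In the direction of $V$ this follows from $\langle I'(u),u\rangle=0$, and in the other directions from the choice of $(x,\eps)$. Lemma~\ref{lem:coer} now gives
\begin{equation}\label{trap}
\mathcal D\simeq\eps^{2a}+\|w\|^2,\qquad\|I'(u)\|\ge c\|w\|-o(\eps^a).
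\end{equation}

\emph{Step 2. A lower bound for the gradient.} We claim that $\|I'(u)\|\ge c\mathcal D$ when $\eps+\|u-V\|$ is small. Otherwise, by \eqref{trap}, there is a sequence with $w=o(\eps^a)$ and $\|I'(u)\|=o(\eps^{2a})$. Put $z=u-V=\eps^a(v_x+o(1))$. Since $|Y|\le aV$,
\[
\int\big|u^p-V^p-pV^{p-1}z\big|\,|Y|\lesssim\int\big(V^{p-1}z^2+|z|^{p+1}\big)=o(\eps^{2a}).
\]
Therefore
\[
\langle I'(u),Y\rangle=\langle I'(V),Y\rangle+\langle I''(V)Y,z\rangle+o(\eps^{2a})=a\eps^{2a}(\kappa+o(1)).
\]
As $\|Y\|$ is bounded, this is a contradiction.

\emph{Step 3. Trapping.} Take smooth positive initial data close in $W^{k,2}$ to $V_{x_0,\eps}$, with $\eps$ small. Apply the estimates above to $\hat u=\mu(u)^{1/(p-1)}u$, which satisfies $\mu(\hat u)=1$ and $\|\partial_t\hat u\|\lesssim R$. As long as they are valid, \eqref{decay} and Step 2 give
\[
\mathcal D'\le-cR\,\mathcal D,\qquad\mathcal D'\le-c\,\mathcal D^2 .
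\]
Divide the trajectory of $\hat u$ into arcs of a small fixed length. Along each arc the center $x$ moves by $O(\eps)=O(\mathcal D^{1/2a})$. Over each completed arc, $\mathcal D$ decreases by a fixed factor. So the total displacement of the center is $O(\mathcal D(0)^{1/2a})$.

By \eqref{trap}, $\eps$ and $\|\hat u-V\|$ also remain small. Hence the estimates are valid for all time if $\mathcal D(0)$ is small. It follows that $\mathcal D\to0$, and so $\eps\to0$ and $\|\hat u-V_{x,\eps}\|\to0$. \qed

\end{document}
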